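# Rank functions and periodic modules for finite dimensional Hopf algebras via the symmetric groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H$ be a finite dimensional Hopf algebra over an algebraically closed field of characteristic $p>0$. For cocommutative $H$, the theory of support varieties rests on rank varieties, which test projectivity against a family of small periodic modules. We construct such a family for every $H$, and for every finite tensor category, with no hypothesis on cohomology. Its members have period and endolength at most $44(p-1)(\dim H)^2$. They detect projectivity and distinguish all thick tensor ideals. In the braided case the bound is linear in $\dim H$, and the resulting support has the tensor product property. The construction uses modular representations of symmetric groups to attach an integer-valued rank function to each prime ideal. As an application, Webb's theorem on Auslander–Reiten components holds for all finite dimensional Hopf algebras.

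## Introduction

Let $u$ be the restricted enveloping algebra of a finite dimensional restricted Lie algebra. The support variety of a $u$-module has two descriptions [FP]. One uses the cohomology algebra of $u$. The other, the rank variety, records the elements $x$ of the restricted nullcone on which the module is not free. Both extend to finite group schemes [FS], [SFB], [FPe]. The second can be phrased without subalgebras: each point carries a periodic module $\kappa$ of bounded size, and the point lies in the support of $X$ exactly when $X\otimes\kappa$ is not projective [BIKP]. At a non-closed point, $\kappa$ is infinite dimensional but has finite length over its endomorphism ring.

Now let $u_\zeta$ be a small quantum group. Its cohomology was computed by Ginzburg–Kumar [GK] and, at small roots of unity, by Bendel–Nakano–Parshall–Pillen [BNPP]. No rank variety was available there, and for this reason the naturality of supports appears in [BNPP, §8.5] as an assumption. Negron–Pevtsova [NP] later found a substitute for Hopf algebras that admit a suitable smooth deformation, and Coulembier [Co2] has applied it to naturality. For a general Hopf algebra, finite generation of cohomology is a conjecture of Etingof–Ostrik [EO]; see [Be]. The cohomological support theories in [BPW], [NVY] rely on it.

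This paper constructs periodic modules which play the role of the points of a rank variety, for an arbitrary finite tensor category. The results are stated in Section 1.2. Chapter 2 collects facts about symmetric groups. Chapter 3 studies which of their simple modules survive in tensor powers modulo a prime ideal. In Chapter 4, counting the rows of the surviving partitions produces a rank function, and Chapter 5 converts it into periodic modules. Chapter 6 treats characteristic zero, where the argument is easier. Applications follow in Chapter 7.

Several earlier ideas are used. Bounding partitions by the growth of tensor powers goes back to Deligne [De]; see [CEO] for characteristic $p$. The inductive system of symmetric group modules attached to an object is studied in [Co1], building on [BK]. Rank functions on triangulated categories are due to Chuang–Lazarev [CL], and their relation with endofinite objects is from [CGMZ]. Recent work on the points of *symmetric* tensor triangulated categories includes [CF], [Sh] and [ISF]. The new step here is to extract an additive, integer-valued function from tensor powers on which only the braid groups act.

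The results fall short of the main conjectures in two ways. We prove neither finite generation of cohomology nor the tensor product property for cohomological support. We also do not show that our modules come from finite dimensional modules over field extensions, as the point modules of a finite group scheme do.

## 1. Preliminaries and Statement of Results

### 1.1. Some notation

Let $k$ be algebraically closed of characteristic $p\ge 0$. Put $c=11(p-1)$ if $p>0$, and $c=1$ if $p=0$.

Let $\mathcal C$ be a finite tensor category over $k$ [EGNO], with unit $\mathbf 1$, simple objects $S_i$ and projective covers $P_i$. Write $|X|$ for the Frobenius–Perron dimension of $X$, and put $|\mathcal C|=\sum_i|S_i||P_i|$. The length of $X$ is at most $|X|$. For the module category of a Hopf algebra $H$, we have $|X|=\dim X$ and $|\mathcal C|=\dim H$.

As an abelian category, $\mathcal C$ consists of the finite dimensional modules over a self-injective algebra. An *object* is a member of $\mathcal C$, while a *module* may be infinite dimensional. The tensor product extends to modules. Let $\underline{\mathrm{Hom}}$ denote stable homomorphisms and $\Omega$ the syzygy functor.

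A *thick ideal* is a full subcategory of $\mathcal C$ which contains the projective objects, has the two-out-of-three property for short exact sequences, and is closed under direct summands and under tensoring with any object on either side. Because $X$ is a summand of $X\otimes X^*\otimes X$, and similarly for $X^*$, a thick ideal contains $X$ if and only if it contains $X^*$.

Suppose that $\mathcal C$ is braided. A proper thick ideal $\mathcal P$ is *prime* if $X\otimes Y\in\mathcal P$ forces $X\in\mathcal P$ or $Y\in\mathcal P$. A short exact sequence is *$\mathcal P$-split* if it splits after tensoring with some object $U\notin\mathcal P$. The basic example, for $Y\notin\mathcal P$ and any $V$, is

$$0\to V\to Y\otimes Y^*\otimes V\to Q\to 0, \tag{1.1.1}$$

where the first map is induced by coevaluation. It is split by $U=Y$.

For any $\mathcal C$, a *rank function* is a function $r$ from isomorphism classes of objects to $\mathbb R_{\ge0}$ such that:

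- $r(X\oplus Y)=r(X)+r(Y)$, and $r$ vanishes on projective objects;
- $r(\Omega X)=r(X)$;
- $r(Y)\le r(X)+r(Z)$ for every exact sequence $0\to X\to Y\to Z\to0$.

This is the notion of [CL] for the stable category of $\mathcal C$.

The *endolength* of a module $M$ is

$$\operatorname{el}(M)=\sum_i|S_i|\cdot\operatorname{length}_{\operatorname{End}M}\operatorname{Hom}(P_i,M).$$

For a Hopf algebra this is the length of $M$ over $\operatorname{End}M$. A *test module* is an indecomposable, non-projective module $\kappa$ of finite endolength which is stably isomorphic to $\Omega^n\kappa$ for some $n>0$. The least such $n$ is its *period*.

### 1.2. Main results

The first theorem is an analogue of Dade's lemma for all finite tensor categories.

**Theorem 1.2.1.** *Let $\mathcal C$ be a finite tensor category, $\mathcal J$ a thick ideal, and $Y$ an object not in $\mathcal J$. There is a test module $\kappa$, of endolength and period at most $4c|\mathcal C|^2$, such that:*

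(a) *$X\otimes\kappa$ and $\kappa\otimes X$ are projective for all $X\in\mathcal J$;*

(b) *$Y\otimes\kappa$ is not projective.*

*In particular, $Y$ is projective if and only if $Y\otimes\kappa$ is projective for all test modules within this bound.*

In the braided case, each prime is represented by a single module.

**Theorem 1.2.2.** *Let $\mathcal C$ be braided and $\mathcal P$ a prime. There is a test module $\kappa_{\mathcal P}$, of endolength and period at most $4c|\mathcal C|$, such that:*

(a) *$X\otimes\kappa_{\mathcal P}$ is projective if and only if $X\in\mathcal P$;*

(b) *every $\mathcal P$-split sequence splits after tensoring with $\kappa_{\mathcal P}$.*

Thus the sets $\mathcal R(X)=\{\kappa_{\mathcal P}: X\otimes\kappa_{\mathcal P}\text{ is not projective}\}$ satisfy $\mathcal R(X\otimes Y)=\mathcal R(X)\cap\mathcal R(Y)$. They realize Balmer's universal support [Ba] by modules of uniformly bounded size.

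Both theorems follow from part (a) of the next result. Part (b) is a numerical form of the tensor product property.

**Theorem 1.2.3.** *Let $\mathcal C$ be braided and $\mathcal P$ a prime.*

(a) *There is an integer-valued rank function $\rho$ which vanishes on $\mathcal P$, is additive on $\mathcal P$-split sequences, and satisfies $\rho(\mathbf 1)>0$ and $\rho(X)\le 2c|X|$ for all $X$.*

(b) *There is a rank function $s$ with $s^{-1}(0)=\mathcal P$, such that $s(X\otimes Y)=s(X)s(Y)$ and $s(X)\le|X|$ for all $X,Y$.*

One function cannot serve for both parts. For the cyclic group of order $p\geq5$, the function $s$ must take the value $2\cos(\pi/p)$ on the Jordan block of size two.

We assume $p>0$ in Chapters 2–5.

## 2. Combinatorics of the Symmetric Groups

For a partition $\lambda$, let $S^\lambda$ be the Specht module and $h(\lambda)$ the number of rows. If $\lambda$ is $p$-regular, let $D^\lambda$ be the simple head of $S^\lambda$. The symbol $\circ$ denotes induction from a Young subgroup. The partition $\lambda\cup\mu$ has the rows of both $\lambda$ and $\mu$, while $\lambda+\mu$ is the rowwise sum.

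### 2.1. Dominance

**Lemma 2.1.1.**

(a) *If $D^\nu$ is a composition factor of $D^\lambda\circ D^\mu$, then $h(\nu)\le h(\lambda)+h(\mu)$. If $\lambda\cup\mu$ is $p$-regular, then $D^{\lambda\cup\mu}$ is such a factor.*

(b) *If $D^{\lambda^1}\boxtimes\cdots\boxtimes D^{\lambda^m}$ is a composition factor of the restriction of $D^\mu$ to a Young subgroup, then $\mu\unlhd\lambda^1+\cdots+\lambda^m$.*

*Proof.* Every factor $D^\nu$ of $S^\tau$ has $\nu\unrhd\tau$, and $D^\tau$ appears once if $\tau$ is $p$-regular [Ja]. Hence $[D^\lambda]$ is $[S^\lambda]$ plus an integer combination of classes $[S^\tau]$ with $\tau\rhd\lambda$. By the Littlewood–Richardson rule, $[S^\lambda\circ S^\mu]$ is $[S^{\lambda\cup\mu}]$ plus more dominant terms. The operation $\cup$ is strictly monotone in each variable, so $[D^\lambda\circ D^\mu]$ has the same form. This proves (a).

In (b), the given module is a factor of the restriction of $S^\mu$. It is therefore a factor of some $S^{\tau^1}\boxtimes\cdots\boxtimes S^{\tau^m}$ with nonzero Littlewood–Richardson coefficient. Then $\mu\unlhd\sum\tau^i\unlhd\sum\lambda^i$. ∎

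### 2.2. Staircases

For $a\ge0$, let $\sigma_a$ be the partition whose *columns* have as lengths the positive terms of

$$a,\quad a-(p-1),\quad a-2(p-1),\quad\dots$$

It is $p$-regular, with $a$ rows and at most $a$ columns. If $a>0$, its last row has length one.

**Lemma 2.2.1.** *If $\lambda$ is $p$-regular and $h(\lambda)\ge a$, then $D^{\sigma_a}$ is a composition factor of the restriction of $D^\lambda$ to the symmetric group of degree $|\sigma_a|$.*

*Proof.* We use Kleshchev's branching theorem [Kl, Thm. 11.2.10]: if $A$ is a normal node of $\lambda$ and $\lambda\setminus A$ is $p$-regular, then $D^{\lambda\setminus A}$ is a factor of the restriction of $D^\lambda$. A removable node is normal if no addable node to its right has the same residue.

Let $c_1\ge\dots\ge c_m>0$ be the column lengths of $\lambda$. Regularity means that $c_t-c_{t+1}\le p-1$ for all $t$, where $c_{m+1}=0$. Let $j<m$ be the largest index with $c_j-c_{j+1}<p-1$. If there is none, put $j=0$; this happens exactly when $\lambda=\sigma_{c_1}$.

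The bottom node $A$ of column $j+1$ is removable, and $\lambda\setminus A$ is $p$-regular. The bottom nodes of columns $j+1,\dots,m$ have contents $t-c_t$, all congruent to one residue $i$ modulo $p$. The addable nodes in columns $j+2,\dots,m$ have residue $i-1$. The one in column $m+1$ has residue $i+c_m$, where $0<c_m<p$. So $A$ is normal.

Removing $A$ preserves the number of rows if $j>0$, and lowers it by one if $j=0$. Repeated removal therefore passes through every $\sigma_a$ with $a\le h(\lambda)$. ∎

**Lemma 2.2.2.** *Let $a>0$ and $n=|\sigma_a|$. Then $\dim D^{\sigma_a}\ge(a/c)^n$.*

*Proof.* The hook lengths in the first row of $\sigma_a$ are $c_m,c_m+p,c_m+2p,\dots$, with $0<c_m<p$. So $\sigma_a$ is a $p$-core, and $D^{\sigma_a}=S^{\sigma_a}$. Every hook has length at most $2a$, and $n\ge a^2/(2(p-1))$. The hook formula gives

$$\dim S^{\sigma_a}\ge\frac{n!}{(2a)^n}\ge\Big(\frac n{2ea}\Big)^n\ge\Big(\frac a{4e(p-1)}\Big)^n.$$

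Finally, $4e<11$. ∎

## 3. Braid Group Actions Modulo a Prime

In this chapter and the next, $\mathcal C$ is braided and $\mathcal P$ is a fixed prime.

### 3.1. Multiplicity objects

Let a group $\Gamma$ act on an object $V$, and let $D$ be a finite dimensional simple $k\Gamma$-module. Choose a finite dimensional quotient $A$ of $k\Gamma$ through which both actions factor. Choose a primitive idempotent $e\in A$ with $eD\ne0$, and put $V_D=eV$. Up to isomorphism, this does not depend on the choices.

We say that $D$ *occurs* in $V$ if $V_D\notin\mathcal P$. Since $V\cong\bigoplus_DV_D^{\oplus\dim D}$,

$$D\text{ occurs in }V\ \Longrightarrow\ \dim D\le|V|. \tag{3.1.1}$$

**Lemma 3.1.1.** *Let $\Gamma'$ be a subgroup of $\Gamma$.*

(a) *A simple $\Gamma'$-module $D'$ occurs in $V$ if and only if it is a composition factor of a simple $\Gamma$-module occurring in $V$.*

(b) *Suppose that $\Gamma'$ has finite index and acts on $V'$. Then $D$ occurs in $\operatorname{Ind}V'$ if and only if $D$ is a composition factor of $\operatorname{Ind}D'$ for some $D'$ occurring in $V'$.*

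*Proof.* (a) Decomposing an idempotent for $D'$ into primitive idempotents of $A$ gives $V_{D'}\cong\bigoplus_DV_D^{\oplus[D:D']}$.

(b) Let $N\le\Gamma'$ be normal of finite index in $\Gamma$. Let $J\subset kN$ be a $\Gamma$-stable ideal of finite codimension which annihilates $V'$ and $D$. Put $A=k\Gamma/Jk\Gamma$ and $A'=k\Gamma'/Jk\Gamma'$. Then $A$ is free over $A'$, so $eA$ is a projective right $A'$-module. It satisfies $\dim(eA\otimes_{A'}D')=[\operatorname{Ind}D':D]$. Hence

$$(\operatorname{Ind}V')_D=eA\otimes_{A'}V'\cong\bigoplus_{D'}(V'_{D'})^{\oplus[\operatorname{Ind}D':D]}.$$

Both assertions follow, since $\mathcal P$ is closed under finite sums and summands. ∎

### 3.2. Compatible lists

Consider a finite list $L$ of pairs $(X_i,\lambda^i)$, $1\le i\le m$, where $X_i$ is an object and $\lambda^i$ is a $p$-regular partition of $n_i$. Let $B_L$ be the inverse image of the Young subgroup $\mathfrak S_{n_1}\times\dots\times\mathfrak S_{n_m}$ in the braid group. It acts on

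$$V_L=X_1^{\otimes n_1}\otimes\cdots\otimes X_m^{\otimes n_m}.$$

Call $L$ *compatible* if the inflation of $D^{\lambda^1}\boxtimes\cdots\boxtimes D^{\lambda^m}$ to $B_L$ occurs in $V_L$. Conjugation by a braid shows that the order of the entries does not matter. We write concatenation of lists additively. The empty list is compatible, because $\mathbf 1\notin\mathcal P$.

**Proposition 3.2.1.**

(a) *A sublist of a compatible list is compatible. If $L$ is compatible, so is $L+(\mathbf 1,(1))$.*

(b) *The list $L+(X,\lambda^1)+\dots+(X,\lambda^m)$ is compatible if and only if $L+(X,\mu)$ is compatible for some $\mu$ such that the restriction of $D^\mu$ has the factor $D^{\lambda^1}\boxtimes\dots\boxtimes D^{\lambda^m}$.*

(c) *Let $0\to X\to Y\to Z\to0$ be exact. If $L+(Y,\nu)$ is compatible, then $L+(X,\lambda)+(Z,\mu)$ is compatible for some $\lambda,\mu$ such that $D^\nu$ is a factor of $D^\lambda\circ D^\mu$. The converse holds if the sequence is $\mathcal P$-split.*

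(d) *The list $L+(\Omega X,\lambda)$ is compatible if and only if $L+(X,\mu)$ is, where $D^\mu\cong D^\lambda\otimes\operatorname{sgn}$.*

*Proof.* (a) For a list $L'+L''$, restrict the action to $B_{L'}$. Then apply Lemma 3.1.1(a) and the equality $(V_{L'}\otimes V_{L''})_{D'}=(V_{L'})_{D'}\otimes V_{L''}$. For the second assertion, the action on $V_L\otimes\mathbf 1$ factors through the surjection which forgets the last strand.

In (b) and (c), all groups involved contain the pure braid group $N$ as a normal subgroup of finite index. By Clifford's theorem, a simple module for such a group is trivial on $N$ as soon as it has one trivial $N$-composition factor. So in Lemma 3.1.1, the module $D$ is trivial on $N$ if and only if the associated $D'$ is. Part (b) now follows from Lemma 3.1.1(a).

(c) Put $n=|\nu|$ and $V=V_L\otimes Y^{\otimes n}$. Filter $V$ by the number of tensor factors lying in $X$. The braiding is natural, so the filtration is stable under the group. The associated graded object is

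$$V_L\otimes(X\oplus Z)^{\otimes n}\cong\bigoplus_{i=0}^n\operatorname{Ind}\big(V_L\otimes X^{\otimes i}\otimes Z^{\otimes(n-i)}\big).$$

Applying an idempotent gives a filtration of $V_D$ with associated graded object $(\operatorname{gr}V)_D$. Thus a module $D$ which occurs in $V$ also occurs in $\operatorname{gr}V$, and Lemma 3.1.1(b) gives the first assertion.

Suppose that $U\notin\mathcal P$ splits the sequence. Then every inclusion in the filtration of $U^{\otimes n}\otimes V$ splits in $\mathcal C$. Retracts of split monomorphisms are split, so

$$U^{\otimes n}\otimes V_D\cong U^{\otimes n}\otimes(\operatorname{gr}V)_D.$$

Since $\mathcal P$ is prime, $V_D\in\mathcal P$ if and only if $(\operatorname{gr}V)_D\in\mathcal P$. This gives the converse.

(d) The stable category is equivalent to $D^b(\mathcal C)$ modulo perfect complexes [Ri]. This equivalence is braided monoidal, because it is induced by the inclusion $\mathcal C\subset D^b(\mathcal C)$. It identifies $\Omega X$ with $X[-1]$. By the sign rule for complexes, there is a stable isomorphism

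$$V_L\otimes(\Omega X)^{\otimes n}\cong(V_L\otimes X^{\otimes n})[-n],$$

which intertwines the two actions up to the sign character of $\mathfrak S_n$. It matches the images of corresponding idempotents. Membership in $\mathcal P$ is invariant under stable isomorphisms and shifts, so (d) follows. ∎

Parts (a) and (b), together with Lemma 2.2.1, give

$$L+(X,\lambda)\text{ compatible and }h(\lambda)\ge a\ \Longrightarrow\ L+(X,\sigma_a)\text{ compatible}. \tag{3.2.1}$$

## 4. Rank Functions

The natural candidate for a rank is the largest $a$ for which $(X,\sigma_a)$ is compatible. In a braided category this number need not be additive, since two compatible lists may have an incompatible sum. We avoid the difficulty by choosing a maximal family of mutually compatible pairs.

### 4.1. Counting rows

Let $\Sigma$ be a set of pairs $(X,a)$, where $X$ is an isomorphism class of objects and $a\in\mathbb N$. A *$\Sigma$-list* is a finite list, repetitions allowed, of pairs $(X,\sigma_a)$ with $(X,a)\in\Sigma$. Call $\Sigma$ *admissible* if every $\Sigma$-list is compatible. By Zorn's lemma, there is a maximal admissible set $\Sigma$, which we fix. It contains every pair $(X,0)$. Define

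$$\delta(X)=\sup\{a:(X,a)\in\Sigma\}.$$

**Proposition 4.1.1.**

(a) *Both $\delta(X)$ and $\delta(\Omega X)$ are at most $c|X|$, and $\delta(\Omega^2X)=\delta(X)$.*

(b) *The function $\delta$ vanishes on $\mathcal P$, and $\delta(\mathbf 1)\ge1$.*

(c) *If $0\to X\to Y\to Z\to0$ is exact, then $\delta(Y)\le\delta(X)+\delta(Z)$.*

(d) *If this sequence is $\mathcal P$-split, then equality holds.*

*Proof.* (a) Suppose that $(X,\sigma_a)$ or $(\Omega X,\sigma_a)$ is compatible, with $a>0$, and put $n=|\sigma_a|$. Proposition 3.2.1(d) and (3.1.1) give $\dim D^{\sigma_a}\le|X|^n$. Hence $a\le c|X|$ by Lemma 2.2.2. Two applications of Proposition 3.2.1(d) show that $X$ and $\Omega^2X$ are interchangeable in any entry of a list. Maximality of $\Sigma$ gives the last assertion.

(b) The first claim is immediate from the definition of occurrence. The second follows from Proposition 3.2.1(a) and maximality.

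(c) Put $b=\delta(Y)$. Let $L$ be a $\Sigma$-list and let $m\ge1$. The list $L+(b+1)m\,(Y,\sigma_b)$ is compatible. Apply Proposition 3.2.1(c) to each of the added entries in turn. By Lemma 2.1.1(a) and (3.2.1), each can be replaced by $(X,\sigma_x)+(Z,\sigma_{b-x})$ for some $x\in\{0,\dots,b\}$. Some value of $x$ appears at least $m$ times. For that value,

$$L+m(X,\sigma_x)+m(Z,\sigma_{b-x})$$

is compatible.

The nonempty finite set of such $x$ shrinks as $L$ and $m$ grow. So one $x$ works for all $L$ and $m$. Then $\Sigma\cup\{(X,x),(Z,b-x)\}$ is admissible, and maximality gives $\delta(X)+\delta(Z)\ge b$.

(d) Put $a=\delta(X)$ and $b=\delta(Z)$. Since $(Z,b+1)\notin\Sigma$, there are a $\Sigma$-list $L_0$ and an integer $m_0$ such that

$$L_0+m_0(Z,\sigma_{b+1})\text{ is not compatible}. \tag{4.1.1}$$

Let $L$ be a $\Sigma$-list and let $m\ge1$. Start from the compatible list

$$L+L_0+m(X,\sigma_a)+(m+m_0)(a+1)(Z,\sigma_b).$$

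Using Proposition 3.2.1(b), merge the copies of $(Z,\sigma_b)$ in the last term in groups of $a+1$. This produces entries $(Z,\mu^j)$ for $1\le j\le m+m_0$. Lemma 2.1.1(b) shows that $\mu^j$ is dominated by the rowwise sum of $a+1$ copies of $\sigma_b$. If $b>0$, it follows that $\sum_{i\ge b}\mu^j_i\ge a+1$.

By (3.2.1) and (4.1.1), fewer than $m_0$ of the $\mu^j$ have more than $b$ rows. So at least $m$ of them have exactly $b$ rows, each of length greater than $a$. This also holds trivially when $b=0$.

All rows of $\sigma_a$ have length at most $a$. Hence, for each such $j$, the partition $\nu^j=\sigma_a\cup\mu^j$ is $p$-regular and has $a+b$ rows. By Lemma 2.1.1(a) and the converse in Proposition 3.2.1(c), we may replace $(X,\sigma_a)+(Z,\mu^j)$ by $(Y,\nu^j)$. Do this $m$ times, apply (3.2.1), and discard the unused entries. We find that $L+m(Y,\sigma_{a+b})$ is compatible. Since $L$ and $m$ were arbitrary, $(Y,a+b)\in\Sigma$. ∎

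### 4.2. Proof of part (a) of Theorem 1.2.3

Put $\rho(X)=\delta(X)+\delta(\Omega X)$. The object $\Omega\mathbf 1\otimes X$ is the direct sum of $\Omega X$ and a projective object, so $\delta(\Omega X)=\delta(\Omega\mathbf 1\otimes X)$. Tensoring with $\Omega\mathbf 1$ preserves exact sequences and $\mathcal P$-split sequences. All the required properties now follow from Proposition 4.1.1. ∎

### 4.3. Proof of part (b) of Theorem 1.2.3

We use the classical Krein–Rutman argument for commuting operators on a cone. Let $K$ be the convex cone of rank functions which vanish on $\mathcal P$ and are additive on $\mathcal P$-split sequences. Give it the topology of pointwise convergence. It is nonzero by part (a).

Put $S=\bigoplus S_i$. Every $r\in K$ satisfies $r(X)\le|X|\,r(S)$. So the set $\{r\in K:r(S)=1\}$ is a compact base for $K$.

The continuous linear operators $T_Yr=r(Y\otimes-)$ preserve $K$, and they commute because $\mathcal C$ is braided. If $Y\notin\mathcal P$, then (1.1.1) gives

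$$r(Y\otimes Y^*\otimes V)\ge r(V). \tag{4.3.1}$$

Thus $T_Y$ kills no nonzero element of $K$.

By compactness and Zorn's lemma, there is a minimal nonzero closed convex subcone $K_0$ stable under all $T_Y$. Fix $Y\notin\mathcal P$. By the Schauder–Tychonoff theorem, the map $r\mapsto T_Yr/(T_Yr)(S)$ has a fixed point in the base of $K_0$. So $T_Y$ has an eigenvector in $K_0$, with an eigenvalue $s(Y)>0$. The elements of $K_0$ with this eigenvalue form a stable closed subcone, which must be $K_0$.

Put $s(Y)=0$ for $Y\in\mathcal P$. For $0\ne r\in K_0$, we now have $r(Y\otimes X)=s(Y)r(X)$ for all $X,Y$. Hence $r=r(\mathbf 1)s$, and $s$ is a multiplicative rank function with zero set $\mathcal P$. Finally, $s(X)^n=s(X^{\otimes n})\le|X|^ns(S)$ for all $n$, so $s(X)\le|X|$. ∎

## 5. Periodic Modules

### 5.1. From rank functions to modules

In this section $\mathcal C$ need not be braided. The stable category of all modules is compactly generated, with the stable category of $\mathcal C$ as its compact part. We use the following result of Conde–Gorsky–Marks–Zvonareva [CGMZ], which rests on Crawley-Boevey's decomposition of additive functions [CB].

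**Theorem 5.1.1.** *Let $r$ be an integer-valued rank function on $\mathcal C$. There is a set $\mathcal K$ of isomorphism classes of indecomposable endofinite objects of the stable module category, together with positive integers $m_\kappa$, such that for every exact triangle $X\xrightarrow{f}Y\to Z\to X[1]$ of objects of $\mathcal C$,*

$$r(X)+r(Y)-r(Z)=\sum_{\kappa\in\mathcal K}m_\kappa\cdot\operatorname{length}_{\underline{\mathrm{End}}\,\kappa}\ \operatorname{im}\underline{\mathrm{Hom}}(f,\kappa). \tag{5.1.1}$$

*The set $\mathcal K$ and the integers $m_\kappa$ are unique.*

Here $\kappa$ is *endofinite* if each $\underline{\mathrm{Hom}}(X,\kappa)$, $X\in\mathcal C$, has finite length over $\underline{\mathrm{End}}\,\kappa$. Such objects are pure-injective. The left side of (5.1.1) is the rank of $f$ for the function $2r$, which is integral in the sense of [CGMZ].

We represent each $\kappa$ by a module with no nonzero projective summand. This module is indecomposable.

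**Lemma 5.1.2.** *Suppose that $r(X)\le C|X|$ for all $X$. Then each $\kappa\in\mathcal K$ is a test module of endolength and period at most $2C|\mathcal C|$. Moreover, $r(X)=0$ if and only if $\underline{\mathrm{Hom}}(X,\kappa)=0$ for all $\kappa\in\mathcal K$.*

*Proof.* Taking $f=\mathrm{id}_X$ in (5.1.1) gives

$$2r(X)=\sum_\kappa m_\kappa\cdot\operatorname{length}\underline{\mathrm{Hom}}(X,\kappa). \tag{5.1.2}$$

This proves the last assertion.

Let $I_i$ be the injective hull of $S_i$. A nonzero map $S_i\to\kappa$ factoring through a projective module would extend to an embedding of $I_i$ in $\kappa$, which is impossible. So $\operatorname{Hom}(S_i,\kappa)=\underline{\mathrm{Hom}}(S_i,\kappa)$, and this has length at most $2C|S_i|$. Now use left exactness of $\operatorname{Hom}(-,\kappa)$ and the equality $[P_j:S_i]=[I_i:S_j]$. They give

$$\operatorname{el}(\kappa)\le\sum_{i,j}|S_j|\,[P_j:S_i]\cdot 2C|S_i|=2C\sum_i|I_i||S_i|=2C|\mathcal C|.$$

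Each $\kappa$ has nonzero socle. By (5.1.2), the set $\mathcal K$ therefore has at most $\sum_i2r(S_i)\le2C|\mathcal C|$ elements. Since $r$ is invariant under $\Omega$, uniqueness in Theorem 5.1.1 shows that $\Omega$ permutes $\mathcal K$. This bounds the periods. ∎

### 5.2. Proof of Theorem 1.2.2

Apply Lemma 5.1.2 to the function $\rho$ of Theorem 1.2.3(a), with $C=2c$. The set $\mathcal K$ is nonempty, and we let $\kappa=\kappa_{\mathcal P}$ be any member.

We first prove (b). Let $0\to X\to Y\to Z\to0$ be $\mathcal P$-split. For any object $V$, the sequence

$$0\to Z^*\otimes V\to Y^*\otimes V\to X^*\otimes V\to0$$

is also $\mathcal P$-split, so $\rho$ is additive on it. Apply (5.1.1) to its connecting map $\partial$. The left side is zero, so $\underline{\mathrm{Hom}}(\partial,\kappa)=0$. Equivalently,

$$\underline{\mathrm{Hom}}(V,X\otimes\kappa)\to\underline{\mathrm{Hom}}(V,Y\otimes\kappa)$$

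is injective. This holds for all $V$, so $X\otimes\kappa\to Y\otimes\kappa$ is a pure monomorphism in the stable category. Its source is endofinite, hence pure-injective. So the map splits stably, and therefore the tensored sequence splits.

Now consider (a). If $X\in\mathcal P$, then $\underline{\mathrm{Hom}}(V,X\otimes\kappa)\cong\underline{\mathrm{Hom}}(X^*\otimes V,\kappa)=0$ for all $V$, by Lemma 5.1.2. Thus $X\otimes\kappa$ is projective. If $X\notin\mathcal P$, then (b) and (1.1.1) show that $\kappa$ is a summand of $X\otimes X^*\otimes\kappa\cong X^*\otimes(X\otimes\kappa)$. So $X\otimes\kappa$ is not projective. ∎

### 5.3. Proof of Theorem 1.2.1

As in [NVY], we pass to the Drinfeld center $\mathcal Z$ of $\mathcal C$, which is a braided finite tensor category. Let $F:\mathcal Z\to\mathcal C$ be the forgetful functor and $I$ its right adjoint. The following facts are standard; see [EGNO, §§6.2, 7.16] and [Shi].

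1. The functors $F$ and $I$ are exact and preserve projective objects.
2. We have $I(X\otimes FW)\cong I(X)\otimes W$ and $|I(X)|=|\mathcal C||X|$.
3. The functor $FI$ is given by the action on $\mathcal C$ of a fixed object of $\mathcal C\boxtimes\mathcal C^{\mathrm{rev}}$. In particular, $FI(X)$ has a finite filtration with sections of the form $S_i\otimes X\otimes S_j$.

**Proposition 5.3.1.** *Let $\mathcal J$ be a thick ideal of $\mathcal C$ and let $Y\notin\mathcal J$. There is an integer-valued rank function $r$ on $\mathcal C$ which vanishes on $\mathcal J$, satisfies $r(X)\le2c|\mathcal C||X|$ for all $X$, and has $r(Y\otimes V)>0$ for some $V$.*

*Proof.* The category $\mathcal J'=F^{-1}(\mathcal J)$ is a thick ideal of $\mathcal Z$. By (3), it contains $I(\mathcal J)$.

Put $W=I(Y\otimes Y^*)$. By adjunction, the coevaluation $F\mathbf 1\to Y\otimes Y^*$ factors through $FW$. So $Y$ is a summand of $FW\otimes Y$, and $W\notin\mathcal J'$.

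In a braided category, any object $X$ is a summand of $X\otimes X\otimes X^*$. Hence no tensor power of $W$ lies in $\mathcal J'$. Choose a thick ideal $\mathcal P\supseteq\mathcal J'$ maximal among those containing no power of $W$. It is prime by the argument of [Ba, Lemma 2.2], which needs only the isomorphisms $X\otimes X'\cong X'\otimes X$.

Let $\rho$ be the function given by Theorem 1.2.3(a) for $\mathcal P$, and put $r=\rho\circ I$. By (1) and (2), this is a rank function with the stated bound. It vanishes on $\mathcal J$. For $V=Y^*\otimes F(W^*)$, the inequality (4.3.1) gives

$$r(Y\otimes V)=\rho(W\otimes W^*)\ge\rho(\mathbf 1)>0.\qquad∎$$

To prove Theorem 1.2.1, apply the proposition to $Y^*\notin\mathcal J$. Lemma 5.1.2 then yields a test module $\kappa$, within the bound $4c|\mathcal C|^2$, such that

$$\underline{\mathrm{Hom}}(V,Y\otimes\kappa)\cong\underline{\mathrm{Hom}}(Y^*\otimes V,\kappa)\ne0.$$

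This is (b). The same lemma gives $\underline{\mathrm{Hom}}(\mathcal J,\kappa)=0$. Since $\mathcal J$ is a two-sided ideal closed under duals, adjunction shows that for $X\in\mathcal J$, no object has a nonzero stable map to $X\otimes\kappa$ or to $\kappa\otimes X$. This is (a). The final assertion is the case in which $\mathcal J$ consists of the projective objects. ∎

## 6. Comparison with Characteristic Zero

Let $p=0$. Chapter 3 holds without change, with all partitions allowed. The arguments from Section 4.2 onward use only Proposition 4.1.1. So it suffices to prove that proposition with $c=1$.

We replace staircases by rectangles. Call $\Sigma$ admissible if, for every $t\ge1$, every list of pairs $(X,(t^a))$ with $(X,a)\in\Sigma$ is compatible. Define $\delta$ from a maximal admissible set as before. By the ordinary branching rule, any partition in a compatible list may be replaced by a partition contained in it.

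For part (a), the hook formula gives $(\dim S^{(t^a)})^{1/(at)}\to a$ as $t\to\infty$. So (3.1.1) yields $a\le|X|$. The rest of (a), and part (b), follow as before, since $(\mathbf 1,(t))$ can be added to any compatible list.

For (c), suppose that $S^\nu$ with $\nu=((2t)^b)$ is a summand of $S^\lambda\circ S^\mu$. Let $x$ and $z$ be the numbers of rows of length at least $t$ in $\lambda$ and $\mu$. Weyl's inequality gives

$$\nu_{x+z+1}\le\lambda_{x+1}+\mu_{z+1}<2t.$$

Hence $x+z\ge b$. The pigeonhole argument of Section 4.1 now applies, with $t$ growing along with $L$ and $m$.

For (d), note that $S^{(t^{a+b})}$ is a summand of $S^{(t^a)}\circ S^{(t^b)}$. The converse in Proposition 3.2.1(c) then gives the result directly.

This proves the theorems of Section 1.2 in all characteristics.

## 7. Applications

### 7.1. Detection of nilpotent cohomology classes

The next result is an analogue of the detection theorem in [SFB].

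**Corollary 7.1.1.** *Let $\mathcal C$ be braided and let $\xi\in\operatorname{Ext}^n_{\mathcal C}(\mathbf 1,\mathbf 1)$ with $n>0$. Then $\xi$ is not nilpotent if and only if $\xi\otimes\kappa_{\mathcal P}$ is a stable isomorphism for some prime $\mathcal P$.*

*Proof.* Suppose that $\xi$ is not nilpotent. The objects on which $\xi$ acts nilpotently form a proper thick ideal. It contains the cone of $\xi$, since $\xi^2$ annihilates that cone. Choose a prime $\mathcal P$ containing this ideal. By Theorem 1.2.2(a), the cone of $\xi\otimes\kappa_{\mathcal P}$ is stably zero. The converse holds because $\kappa_{\mathcal P}$ is not projective. ∎

### 7.2. Auslander–Reiten components

Webb [We] determined the possible tree classes of stable Auslander–Reiten components for finite groups. Kerner–Zacharia [KZ] treated components of finite complexity over self-injective algebras. We follow Okuyama's method [Ok] of using a subadditive function invariant under the translation.

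**Theorem 7.2.1.** *Let $H$ be a finite dimensional Hopf algebra over $k$.*

(a) *The tree class of each component of the stable Auslander–Reiten quiver of $H$ is a finite or infinite Dynkin diagram, or a Euclidean diagram.*

(b) *The middle term of an almost split sequence has at most four non-projective indecomposable summands, counted with multiplicity.*

*Proof.* Let $\Theta$ be a component and let $Y\in\Theta$. Apply Proposition 5.3.1 with $\mathcal J$ the ideal of projective objects, obtaining $r$ and $V$.

The Auslander–Reiten translation is $\tau=\Omega^2\nu$, where $\nu$ is the twist by a Nakayama automorphism. This automorphism can be chosen of finite order $n$ [FMS]. The integer-valued rank function

$$d(X)=\sum_{j=0}^{n-1}r(\nu^jX\otimes V)$$

is then invariant under $\tau$, and $d(Y)>0$.

For an almost split sequence $0\to\tau X\to E\to X\to0$, we have $d(E)\le2d(X)$. So if $d$ vanishes at a vertex of $\Theta$, it vanishes at all neighboring vertices. Since $\Theta$ is connected, $d$ is positive on $\Theta$. It therefore induces a positive subadditive function on the tree class, and (a) follows from the theorem of Happel–Preiser–Ringel [HPR].

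Let $E'$ be a non-projective indecomposable summand of $E$. Then $\tau X$ is a summand of the middle term of the almost split sequence ending in $E'$. So $d(X)\le2d(E')$. Together with $d(E)\le2d(X)$, this proves (b). ∎
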